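\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[A sphere theorem for symplectic pairs]{A sphere theorem for four-dimensional symplectic pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed four-manifold with a symplectic pair is either aspherical or a flat sphere bundle. A similar alternative holds for a single taut foliation with an invariant transverse area form.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{symplectic pair} on a four-manifold $M$ \cite{BK, KM} consists of two closed two-forms $\omega$ and $\eta$ such that $\omega^2=\eta^2=0$ and $\omega\wedge\eta$ is a volume form. Their kernels are tangent to two transverse foliations $\F_\omega$ and $\F_\eta$, the \emph{characteristic foliations}. The forms
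$$\Omega_+=\eta+\omega,\qquad \Omega_-=\eta-\omega$$
are symplectic and induce opposite orientations. Examples include flat symplectic surface bundles, quotients of the bidisc and suitable Gompf sums \cite{BK}. Manifolds are assumed connected.

Bande and Ghiggini \cite{BG} proved that a closed four-manifold with a symplectic pair is symplectically minimal. They also proved that it is a flat sphere bundle if it contains an embedded symplectic sphere of nonnegative self-intersection. Seiberg--Witten theory gives restrictions in the presence of smoothly embedded spheres as well; see Li \cite{Li}. These results all start from an embedded sphere, and so they do not decide, for instance, which simply connected manifolds carry a symplectic pair. Our first theorem needs only a homotopically nontrivial map from a sphere of any dimension $k\ge2$.

\begin{thm}\label{pairs}
Let $M$ be a closed four-manifold with a symplectic pair. Then either $M$ is aspherical, or $M$ is a flat symplectic sphere bundle over a surface and the fibres are the leaves of one characteristic foliation. In particular, if $\pi_1(M)$ is finite, then $M$ is $S^2\times S^2$ with a product pair.
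\end{thm}

\begin{rem}
Over a base of positive genus, every spherical class of a sphere bundle is a multiple of the fibre. Hence a spherical class of nonzero square exists only for the product pairs on $S^2\times S^2$, where all squares are even. This recovers the minimality theorem and the list of manifolds in \cite{BG}.
\end{rem}

The proof needs only one of the two foliations. We call $(\omega,\eta)$ a \emph{weak symplectic pair} if both forms are closed, $\omega^2=0$, and $\omega\wedge\eta$ is a volume form. Thus $\F_\omega$ has an invariant transverse area form, and it is taut in the sense that a closed two-form is positive on its leaves. Every oriented surface bundle over an oriented surface whose fibre is nonzero in real homology is an example, whether or not it is flat.

\begin{thm}\label{weak}
Let $M$ be a closed four-manifold with a weak symplectic pair $(\omega,\eta)$.
\begin{enumerate}
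\item If $M$ is not aspherical, then it is a sphere bundle over a surface, and $\F_\omega$ is either the foliation by the fibres or is transverse to the fibres.
\item If $M$ is aspherical, then every map $v\colon\Sigma\to M$ from a closed oriented surface of genus $g\ge1$ satisfies
$$|\langle e(T\F_\omega),v_*[\Sigma]\rangle|\le 2g-2.$$
\end{enumerate}
\end{thm}

Tautness cannot be omitted, as is shown by the torus fibration $S^1\times S^3\to S^2$. Theorem~\ref{weak} is a four-dimensional counterpart of results of Novikov, Thurston and Gabai on taut foliations of three-manifolds; see \cite{CC}.

In the presence of two foliations one might hope that the universal cover splits as a product. This is false, but the universal cover does embed in the product of its two leaf spaces.

\begin{thm}\label{cover}
\begin{enumerate}
\item Let $M$ be a closed aspherical four-manifold with a symplectic pair. All leaves of the characteristic foliations are $\pi_1$-injective and lift to properly embedded planes in the universal cover $\widetilde M$. Two lifted leaves of different foliations meet in at most one point.
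\item There is a symplectic pair on $T^4$ for which a leaf of $\F_\omega$ is disjoint from a leaf of $\F_\eta$. Its lift to the universal cover is not a product.
\end{enumerate}
\end{thm}

We give three applications. Call a torus in $M$ \emph{split} if it is the core of a neighbourhood $(\R^2/\Lambda)\times D^2$, with $\Lambda$ a lattice, in whose coordinates $(q,p)$ one has $\omega=dq_1\wedge dp_1$ and $\eta=dq_2\wedge dp_2$. In a product of surfaces, every product of two simple closed curves is split.

\begin{cor}\label{applications}
\begin{enumerate}
\item Let $M$ be a closed simply connected four-manifold with indefinite intersection form. If $M$ has a metric for which all products of harmonic forms are harmonic, then $M$ is diffeomorphic to $S^2\times S^2$.
\item If $M$ is closed and aspherical and has a symplectic pair, its simplicial volume satisfies $\|M\|\ge4|\chi(M)|$.
\item For $M$ as in \textup{(2)}, any Luttinger surgeries along disjoint split tori produce an aspherical manifold.
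\end{enumerate}
\end{cor}

\begin{rem}
The metrics in (1) were studied by Kotschick \cite{K}. Concerning (3), Baykur \cite{Bay} recently proved by a gluing argument that two families of homology $S^2\times S^2$'s, due to Fintushel--Park--Stern and to Akhmedov--Park, are aspherical. Part (3) recovers the symplectic member of the first family and applies to every configuration of disjoint product tori in a product of surfaces of positive genus. It does not treat his surgeries of higher multiplicity.

Part (3) also applies to the Lidman--Piccirillo manifold $Z$ whose simple connectivity is left open by Wuebben \cite{Wu}. By \cite[Sections 2 and 3]{Wu}, $Z$ is obtained from a flat symplectic genus two bundle over a genus two surface by Luttinger surgeries along four disjoint split tori. Therefore $Z$ is aspherical.
\end{rem}

Up to rescaling $\omega$, a weak symplectic pair is the same as two symplectic forms which induce opposite orientations and satisfy $(\Omega_+-\Omega_-)^2=0$. Our proof uses this equation in an essential way. We do not know whether every manifold which is symplectic for both orientations (\emph{amphisymplectic} in \cite{BG}) is aspherical or a sphere bundle. We also leave open whether $\widetilde M$ is diffeomorphic to $\R^4$ in the aspherical case.

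In Section~\ref{sec: index} we attach a functional to a weak symplectic pair and show that its conformal critical points are pseudoholomorphic unless they satisfy an Euler class inequality. Section~\ref{sec: existence} produces critical points. The results stated above are proved in Section~\ref{sec: main}.

\section{Index formulas}\label{sec: index}

Webster \cite{We} showed that the complex points of a non-holomorphic minimal surface in a K\"ahler surface are isolated and have negative index; see Chen and Tian \cite{CT} for symplectic four-manifolds. In this section we use the same phenomenon for two almost complex structures at once, and then count zeros as Eells and Wood \cite{EW} did for harmonic maps between surfaces.

Let $(\omega,\eta)$ be a weak symplectic pair on a closed four-manifold $M$. Put $V=\ker\omega$. The form $\eta$ is nondegenerate on $V$, so $TM=V\oplus H$, where $H$ is the $\eta$-orthogonal of $V$. Write $\eta|_H=f\omega|_H$ and set $B=f\omega$. After multiplying $\omega$ by a large constant, we may assume that $|f|\le\frac12$. For a symplectic pair, $B=0$ and $H=\ker\eta$.

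Choose complex structures $J_V$ and $J_H$ compatible with $\eta|_V$ and $\omega|_H$. Denote their first Chern classes by $e_V$ and $e_H$, and let $J_\pm=J_V\oplus(\pm J_H)$. There is a single metric $\langle\cdot,\cdot\rangle$ for which
$$\kappa_\pm:=\langle J_\pm\cdot,\cdot\rangle=\eta-B\pm\omega .$$
The forms $\Omega_\pm=\eta\pm\omega=\kappa_\pm+B$ are symplectic and compatible with $J_\pm$. Replacing $\omega$ by $-\omega$ exchanges $J_+$ and $J_-$, and leaves the metric, $B$ and $e_V$ unchanged.

For a map $u$ from a Riemann surface $\Sigma$ to $M$ define
\begin{equation}\label{energy}
\E(u)=\frac12\int_\Sigma|du|^2+\int_\Sigma u^*B .
\end{equation}
Extend the metric complex bilinearly, let $\nabla$ be its Levi-Civita connection, and let $z=x+iy$ be a holomorphic coordinate. We call $u$ \emph{critical} if it solves the Euler--Lagrange equation $\langle\nabla_xu_x+\nabla_yu_y,X\rangle=dB(X,u_x,u_y)$ for all $X$, that is,
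\begin{equation}\label{EL}
\langle\nabla_{\bar z}u_z,X\rangle=-\tfrac i2\,dB(X,u_z,u_{\bar z}).
\end{equation}
The integrand of $\E$ equals $u^*\Omega_\pm+\frac12|u_y-J_\pm u_x|^2dx\wedge dy$, so $J_\pm$-holomorphic maps are critical. Taking $X=u_z$ in \eqref{EL} shows that $\langle u_z,u_z\rangle dz^2$ is holomorphic. We call $u$ \emph{conformal} if this differential vanishes. Every critical sphere is therefore conformal.

Let $E$ and $F$ be local sections of $V^{1,0}$ and $H^{1,0}$ with $\langle E,\bar E\rangle=\langle F,\bar F\rangle=1$, and write
$$u_z=a_VE+b_V\bar E+a_HF+b_H\bar F .$$
The map $u$ is $J_+$-holomorphic when $b_V=b_H=0$, and $J_-$-holomorphic when $b_V=a_H=0$. It is conformal when
\begin{equation}\label{conformal}
a_Vb_V+a_Hb_H=0 .
\end{equation}

\begin{lemma}\label{key}
If $u$ is critical and conformal, then
\begin{align*}
|\partial_{\bar z}b_V|&\le C|du|\,|b_V|,\\
|\partial_{\bar z}b_H|&\le C|du|\,(|b_H|+|b_V|),\\
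|\partial_{\bar z}a_H|&\le C|du|\,(|a_H|+|b_V|),
\end{align*}
where $C$ is uniform on compact subsets of the domain of $E$ and $F$.
\end{lemma}

\begin{proof}
For a local complex vector field $X$, define a sesquilinear form on $TM\otimes\C$ by
$$Q_X(\xi,\zeta)=\langle\xi,\nabla_{\bar\zeta}X\rangle-\tfrac i2\,dB(X,\xi,\bar\zeta).$$
By \eqref{EL} we have $\partial_{\bar z}\langle u_z,X\rangle=Q_X(u_z,u_z)$.

Let $(J,\kappa)$ be one of $(J_\pm,\kappa_\pm)$, and suppose that $X$ and $\xi$ have type $(1,0)$ for $J$. Since $\nabla J$ anticommutes with $J$, every covariant derivative of $\kappa$ vanishes on pairs of vectors of opposite types. Hence
$$d\kappa(X,\xi,\bar\xi)=(\nabla_{\bar\xi}\kappa)(X,\xi)
=\langle(i-J)\nabla_{\bar\xi}X,\xi\rangle=2i\langle\nabla_{\bar\xi}X,\xi\rangle .$$
It follows that $Q_X(\xi,\xi)=-\frac i2\,d(\kappa+B)(X,\xi,\bar\xi)=0$. By polarisation, $Q_X$ vanishes identically on the vectors of type $(1,0)$.

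These vectors are spanned by $E,F$ for $J_+$ and by $E,\bar F$ for $J_-$. So $Q_F$ vanishes on the first span and $Q_{\bar F}$ on the second. As $b_H=\langle u_z,F\rangle$ and $a_H=\langle u_z,\bar F\rangle$, this gives the last two inequalities.

The form $Q_E$ vanishes on both spans. Thus every term of $\partial_{\bar z}b_V=Q_E(u_z,u_z)$ contains one of the factors $b_V$, $\bar b_V$, $a_H\bar b_H$ or $b_H\bar a_H$. By \eqref{conformal} we have $|a_Hb_H|=|a_Vb_V|$, and the first inequality follows.
\end{proof}

We recall the similarity principle \cite[Section 2.3]{MS}: if a function on a connected open subset of $\C$ locally satisfies $|\partial_{\bar z}h|\le C|h|$, then either it vanishes identically or its zeros are isolated and have positive index. For a cohomology class $\theta$ we write $\theta(u)$ for its value on $u_*[\Sigma]$.

\begin{prop}\label{index}
Let $u\colon\Sigma\to M$ be a conformal critical map from a closed Riemann surface of genus $g$.
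\begin{enumerate}
\item Either $e_V(u)\le2g-2$, or $u$ is holomorphic for $J_+$ or for $J_-$.
\item If $u$ is $J_+$-holomorphic and not contained in a leaf of $\F_\omega$, then $e_H(u)\ge2-2g$. Equality holds exactly when $u$ is transverse to $\F_\omega$.
\end{enumerate}
\end{prop}

\begin{proof}
The expression $b_V\bar E\otimes dz$ is a global section of $u^*V^{0,1}\otimes K_\Sigma$, a line bundle of degree $2g-2-e_V(u)$. If the section is not identically zero, this degree is nonnegative by Lemma~\ref{key} and the similarity principle. If $b_V\equiv0$, the similarity principle applies to both $a_H$ and $b_H$. Their product vanishes by \eqref{conformal}, so one of them vanishes identically. This proves (1).

In (2), $a_HF\otimes dz$ is a nonzero section of a line bundle of degree $2g-2+e_H(u)$. Its zeros have positive index, and they are the points where $u$ is not transverse to $\F_\omega$.
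\end{proof}

For embedded curves, part (2) is the tangency formula of Mu\~noz and Presas used in \cite{BG}.

\section{Existence of critical maps}\label{sec: existence}

In this section $M$ may be any closed Riemannian manifold, and $B$ any two-form with $|B(X,Y)|\le\frac12|X||Y|$. The functional \eqref{energy} is conformally invariant and satisfies
$$\tfrac14\int|du|^2\le\E(u)\le\tfrac34\int|du|^2 .$$
For $B=0$ the results below go back to Sacks and Uhlenbeck \cite{SU} and to Schoen and Yau \cite{ScY}. In general $\E$ depends on the orientation of the domain, so we give proofs. We use the heat flow, in the spirit of Struwe \cite{St}; with a two-form it has been studied by Branding \cite{Br}.

Fix a conformal metric on a closed Riemann surface $\Sigma$. After an isometric embedding of $M$ in Euclidean space, the negative $L^2$-gradient flow of $\E$ is a semilinear system $\partial_tu-\Delta u=\Gamma(u)(du,du)$. We use the following standard facts about such systems.
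\begin{itemize}
\item A smooth initial map has a unique smooth solution on a maximal interval $[0,T)$, which depends continuously on the initial map.
\item A bound for $|du|$ on a parabolic cylinder gives bounds for all derivatives on smaller cylinders.
\item If $|du|$ is bounded, then $T=\infty$.
\end{itemize}
Along the flow,
\begin{equation}\label{decay}
\frac d{dt}\E(u(t))=-\int_\Sigma|\partial_tu|^2 .
\end{equation}

\begin{lemma}\label{bubble}
Let $u_n\colon\Sigma\times[0,t_n]\to M$ be solutions with $\E(u_n(0))$ bounded and $t_n$ bounded away from zero. Suppose that the maximum $\lambda_n$ of $|du_n|$ is attained at $(x_n,t_n)$, that $\lambda_n\to\infty$, and that
$$\E(u_n(t_n-\lambda_n^{-2}))-\E(u_n(t_n))\to0 .$$
Then, in a holomorphic chart, a subsequence of the maps $z\mapsto u_n(x_n+z/\lambda_n,t_n)$ converges in $C^\infty_{\rm loc}(\C)$ to the restriction of a nonconstant critical sphere.
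\end{lemma}

\begin{proof}
We may assume that $x_n$ converges. The maps $u_n(x_n+z/\lambda_n,t_n+s/\lambda_n^2)$, for $-1\le s\le0$, have uniformly bounded gradient. A subsequence therefore converges smoothly on compact subsets of $\C\times(-1,0]$. The integral $\iint|\partial_tu|^2$ is invariant under this rescaling, so by \eqref{decay} the limit $w$ is independent of $s$. Thus $w\colon\C\to M$ is critical, has finite energy, and has $dw(0)\ne0$.

Since a point has zero capacity, $w$ is a $W^{1,2}$ weak solution of \eqref{EL} on $S^2$. Such solutions are continuous by Rivi\`ere's regularity theorem for conformally invariant functionals \cite{R}, and hence smooth.
\end{proof}

For a single maximal solution $u$ there are now two possibilities.
\begin{itemize}
\item[(A)] The gradient is bounded. Then $T=\infty$, and by \eqref{decay} some sequence $u(t_n)$ converges smoothly to a critical map. This map is homotopic to $u(0)$ and has no larger value of $\E$.
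\item[(B)] The gradient is unbounded. Choose $(x_n,t_n)$ to maximise $|du|$ on $\Sigma\times[0,T_n]$, where $T_n\uparrow T$. Then $t_n\to T$, and Lemma~\ref{bubble} applies because $\E(u(t))$ has a limit as $t\to T$.
\end{itemize}

The next proposition lets us use the one-sided inequality of Proposition~\ref{index}(1). Following the sign of a characteristic number through bubbling is an idea from the work of Siu and Yau \cite{SY}.

\begin{prop}\label{spheres}
Let $\theta\in H^2(M;\Z)$. If $M$ is not aspherical, there is a nonconstant critical sphere $u$ with $\theta(u)\ge0$.
\end{prop}

\begin{proof}
Assume that $\theta$ is negative on every nonconstant critical sphere. We show first that there are no such spheres, and then that $M$ is aspherical.

\emph{Step 1.} Suppose that a nonconstant critical sphere exists. Composing it with a reflection gives a smooth map on which $\theta$ is positive, so we can define
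$$m=\inf\{\E(u): u\in C^\infty(S^2,M),\ \theta(u)>0\}.$$
Representing $\theta$ by a two-form, we find $\delta>0$ such that $\E(u)\ge\delta$ whenever $\theta(u)\neq0$. Start the flow from a map $u_0$ with $\theta(u_0)>0$ and $\E(u_0)<m+\delta/2$. Our assumption excludes (A). So (B) gives a critical sphere $w$, with $\theta(w)<0$ and hence $\E(w)\ge\delta$.

We cut $w$ out of $u(t_n)$. On the disc $|z|\le R$ of the rescaled chart, replace $u(t_n)$ by maps which have the same boundary values and converge in $C^1$ to $w(R^2/\bar z)$. The Dirichlet energy of the latter map tends to zero as $R\to\infty$. Take $R$ large, then $n$ large, and smooth the result. We obtain a map $u'$ with
$$\theta(u')=\theta(u_0)-\theta(w)>0,\qquad \E(u')\le\E(u_0)-\E(w)+\delta/4<m .$$
This contradicts the definition of $m$.

\emph{Step 2.} Suppose that $k\ge2$ is least with $\pi_k(M)\ne0$. Let $P=S^{k-2}$, or a point if $k=2$. By the Hurewicz theorem, and since $P\times S^2$ maps to $S^k$ with degree one, there is a smooth map $U\colon P\times S^2\to M$ with a lift representing a nonzero class in $H_k(\widetilde M)$. Let $u_p(t)$ be the flow starting at $U(p,\cdot)$.

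By Step 1, each $u_p$ satisfies (A) with a constant limit. So $\E(u_p(t))$ decreases to zero, and it does so uniformly in $p$ by Dini's theorem. Moreover $|du_p(t)|$ is uniformly bounded. Otherwise, its maximum points on $P\times S^2\times[0,n]$ would occur at times $t_n\to\infty$, and Lemma~\ref{bubble} would give a nonconstant critical sphere.

The second derivatives are therefore uniformly bounded as well. As the energy tends to zero, $|du_p(t)|\to0$ uniformly. For large $t$, the map $(p,z)\mapsto u_p(z,t)$ is then homotopic to one that factors through $P$. The homotopies lift to $\widetilde M$, and $H_k(P)=0$, which is a contradiction.
\end{proof}

\begin{prop}\label{surfaces}
Suppose that all critical spheres are constant. Let $v\colon\Sigma\to M$ be a map from a closed oriented surface of positive genus which sends no essential simple closed curve to a contractible loop. Then $v_*[\Sigma]$ is represented by a conformal critical map, for some complex structure on $\Sigma$.
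\end{prop}

\begin{proof}
Let $\mathcal S$ be the set of smooth maps homotopic to $v\circ\varphi$ for some orientation-preserving diffeomorphism $\varphi$. Let $m$ be the infimum of $\E_j(u)$ over $u\in\mathcal S$ and positively oriented complex structures $j$, and take a minimising sequence $(u_n,j_n)$.

Let $\ell$ be the length of a shortest noncontractible loop in $M$. On an embedded essential annulus conformal to $[0,\mu]\times\R/\Z$ we have $\int|du_n|^2\ge\mu\ell^2$. So the moduli $\mu$ of such annuli are bounded. By the collar lemma and Mumford's compactness theorem, or their elementary analogues for tori, we may reparametrise and pass to a subsequence so that $j_n\to j$ smoothly. Then $\E_j(u_n)\to m$.

By (A) we may replace each $u_n$ by a map which is critical for $j$. Lemma~\ref{bubble}, applied to these stationary solutions, bounds their gradients. A subsequence therefore converges smoothly to a critical map $u\in\mathcal S$ with $\E_j(u)=m$. The term $\int u^*B$ does not involve $j$, so $j$ is a critical point of the Dirichlet energy of $u$. This means that $u$ is conformal.
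\end{proof}

\section{Proof of the main theorems}\label{sec: main}

We first collect the results we need from symplectic topology. A symplectic four-manifold is \emph{rational or ruled} if it is $\C\PP^2$, a sphere bundle with symplectic fibres, or a blow-up of one of these. A sphere bundle over $S^2$ with symplectic fibres is a symplectic product or a one-point blow-up of $\C\PP^2$, and conversely \cite{MC, W}.

\begin{thm}\label{known}
Let $(M,\Omega)$ be a closed symplectic four-manifold and $J$ any compatible almost complex structure.
\begin{itemize}
\item[(a)] \textup{(\cite[Lemma 2.1]{Z}; for spheres with $c_1\ge2$, \cite{MC2}.)} If a simple $J$-holomorphic curve has $c_1>0$, then either it is an embedded sphere of square $-1$, or $(M,\Omega)$ is rational or ruled.
\item[(b)] \textup{(\cite{MC, W}.)} Let $S$ be an embedded symplectic sphere of square $-1$ or $0$. Then $[S]$ is a sum of classes of nonconstant $J$-holomorphic spheres. If $S\cdot S=0$, one of these spheres can be chosen through any given point. If in addition $[S]$ is not a sum of two or more such classes, the $J$-holomorphic spheres in the class $[S]$ are the fibres of a smooth fibration of $M$.
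\item[(c)] \textup{(\cite{T}.)} If $M$ has a metric of positive scalar curvature, then $b_+(M)=1$.
\end{itemize}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{weak}\textup{(1)}]
Proposition~\ref{spheres} gives a nonconstant critical sphere $u$ with $e_V(u)\ge0$. By Proposition~\ref{index}(1), after changing the sign of $\omega$ if necessary, $u$ is $J_+$-holomorphic. We may replace it by the underlying simple sphere.

If $u$ lies in a leaf, it parametrises that leaf. Then $e_V(u)=2$, and $e_H(u)=0$ by Reeb stability \cite{CC}. Otherwise $e_H(u)\ge2$ by Proposition~\ref{index}(2). In both cases $c_1(u)=e_V(u)+e_H(u)\ge2$, so $(M,\Omega_+)$ is rational or ruled by Theorem~\ref{known}(a). Such manifolds have metrics of positive scalar curvature. Applying Theorem~\ref{known}(c) to $\Omega_+$ and to $\Omega_-$ gives $b_+=b_-=1$. Hence $(M,\Omega_+)$ is a sphere bundle with a symplectic fibre $S$.

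Suppose first that $\int_S\omega=0$. The form $\omega$ is nonnegative on $J_+$-complex lines, and vanishes only on $V$. By Theorem~\ref{known}(b), every point therefore lies on a nonconstant holomorphic sphere contained in a leaf. So all leaves are spheres, and by Reeb stability they form a fibration.

Suppose next that the base is a sphere. Then there is an embedded symplectic sphere $S'$ with $S\cdot S'=1$ and $S'\cdot S'=-k$, where $k\in\{0,1\}$. The integrals $\alpha=\int_S\omega$ and $\beta=\int_{S'}\omega$ are nonnegative by Theorem~\ref{known}(b), and
$$0=[\omega]^2=\alpha(2\beta+k\alpha).$$
Thus either $\alpha=0$ or $\beta=k=0$, and the previous paragraph applies to $S$ or to $S'$.

Finally, suppose that the base has positive genus and $\int_S\omega\ne0$. The class of any nonconstant $J_+$-holomorphic sphere is then a positive multiple of $[S]$. Applied to $u$, this gives $e_V(S)\ge0$. By Theorem~\ref{known}(b), it also shows that $M$ is fibred by $J_+$-holomorphic spheres in the class $[S]$. These are not leaves, so $e_H(S)\ge2$. Since $e_V(S)+e_H(S)=2$, we get
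\begin{equation}\label{fibre}
e_V(S)=0,\qquad e_H(S)=2 .
\end{equation}
By Proposition~\ref{index}(2), every fibre is transverse to $\F_\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pairs}]
Suppose that $M$ is not aspherical and that $\F_\omega$ is not a fibration by spheres. By the previous proof, $M$ is fibred by $J_+$-holomorphic spheres satisfying \eqref{fibre}. Since $e_V(S)<2$, Proposition~\ref{index}(2) for the pair $(\eta,\omega)$ shows that the fibres are leaves of $\F_\eta$.

So one of the two foliations is a sphere fibration. The other is transverse to it, and is therefore a flat connection with area-preserving holonomy. If $\pi_1(M)$ is finite, then $M$ is not aspherical and the base is $S^2$. The holonomy is then trivial, and the pair is a product.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{weak}\textup{(2)}]
Since $\pi_2(M)=0$, a critical sphere has $e_V=0$. It is holomorphic by Proposition~\ref{index}(1), and hence constant. As we may reverse the orientation of $\Sigma$, it suffices to prove that $e_V(v)\le2g-2$.

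We use induction on $g$. If an essential simple closed curve has contractible image, surgery along it replaces $\Sigma$ by a surface of genus $g-1$, or by two surfaces of smaller genera with sum $g$. Spheres contribute zero, so the inequality follows. Otherwise, by Propositions~\ref{surfaces} and \ref{index}(1), we may assume that $v$ is nonconstant and $J_+$-holomorphic.

If $v$ lies in a leaf, it covers a compact leaf $L$. This leaf has positive $\eta$-area, so it is not a sphere, and $e_V(v)=\deg(v)\chi(L)\le0$. If $v$ does not lie in a leaf, then $e_H(v)\ge2-2g$. Both alternatives in Theorem~\ref{known}(a) contradict $\pi_2(M)=0$, so $e_V(v)+e_H(v)\le0$. Hence $e_V(v)\le2g-2$.
\end{proof}

For Theorem~\ref{cover} we need a version of Proposition~\ref{index} for discs. Let $M$ be aspherical with a symplectic pair, so that $B=0$. Lift all structures to the contractible manifold $\widetilde M$, where $E$ and $F$ can be chosen globally.

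\begin{lemma}\label{discs}
A smooth Jordan curve in $\widetilde M$ which is tangent to $V$ is contractible in its leaf. No Jordan curve in $\widetilde M$ is the union of a smooth arc tangent to $V$ and a smooth arc tangent to $H$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a curve of either kind, and let $D$ be the closed unit disc. Since $\widetilde M$ covers a closed manifold, Morrey's solution of the Plateau problem \cite{Mo} applies. It gives a continuous map $u\colon D\to\widetilde M$ of finite energy which is harmonic and conformal in the interior, and maps $\partial D$ homeomorphically onto $\gamma$. By \cite{HH}, $u$ is smooth up to the boundary away from the preimages of the corners, of which there are at most two.

Lemma~\ref{key}, applied to the pairs $(\omega,\pm\eta)$ and $(\eta,\pm\omega)$, shows that each of $a_V,b_V,a_H,b_H$ satisfies
\begin{equation}\label{vekua}
|\partial_{\bar z}h|\le C|du|\,|h| .
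\end{equation}
So does the product $a_Vb_V$.

\emph{Step 1: decay of the energy.} For $z_0\in D$ let $D_r=D\cap\{|z-z_0|\le r\}$ and $\phi(r)=\int_{D_r}|du|^2$. Let $\ell(r)$ be the length of $u$ along $D\cap\{|z-z_0|=r\}$. Take $r$ below a threshold independent of $z_0$, so that $u(D_r)$ has small diameter. The corners of $\gamma$ are right angles, so the length of a short subarc is comparable to the distance between its ends. Hence $u|_{\partial D_r}$ has length $\lambda\le C\ell(r)$.

Let $\rho$ be the distance from a point of $u(\partial D_r)$. Harmonicity gives $\Delta(\rho^2\circ u)\ge|du|^2$. Along $\partial D_r$, the normal and tangential derivatives of $u$ have the same norm. The divergence theorem therefore gives $\phi(r)\le2\lambda^2$. At a corner one first removes small half-discs; by finiteness of the energy, their radii can be chosen so that the lengths of the images of their circular arcs tend to zero.

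By the Cauchy--Schwarz inequality, $\ell(r)^2\le2\pi r\phi'(r)$ for almost every $r$. Thus $\phi(r)\le Cr\phi'(r)$, and so $\phi(r)\le Cr^{2\alpha}$ for some $\alpha>0$, uniformly in $z_0$.

\emph{Step 2: factorisation.} Let $h$ satisfy \eqref{vekua}, and write $\partial_{\bar z}h=Ah$ with $|A|\le C|du|$. Summing over dyadic annuli, Step 1 gives $\int_{D_r}|A|/|z-z_0|\le Cr^\alpha$. The Cauchy transform
$$w_0(z)=\frac1\pi\int_D\frac{A(\zeta)}{z-\zeta}\,d^2\zeta$$
is therefore continuous on the Riemann sphere. It is holomorphic outside $D$. The function $w(z)=w_0(z)+\overline{w_0(1/\bar z)}$ is then continuous on $D$, is real on $\partial D$, and satisfies $\partial_{\bar z}w=A$. Hence $h=e^wh_0$ with $h_0$ holomorphic in the interior.

\emph{Step 3: reflection.} In polar coordinates, along $\partial D$ we have
\begin{equation}\label{boundary}
8z^2a_Vb_V=|u_r^V|^2-|u_\theta^V|^2-2i\langle u_r^V,u_\theta^V\rangle,
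\end{equation}
where superscripts denote components. The same formula holds for $H$. Since $u_\theta$ lies in $V$ or in $H$, and is orthogonal to $u_r$, the right hand side is real.

Apply Step 2 to $h=a_Vb_V$. The quadratic differential $h_0\,dz^2$ is integrable and real along $\partial D$. By Schwarz reflection it extends holomorphically to the sphere minus at most two points. Integrability allows at most simple poles there. A nonzero meromorphic quadratic differential on the sphere has at least four poles, counted with multiplicity. So $a_Vb_V\equiv0$, and $a_Hb_H\equiv0$ by \eqref{conformal}.

On an arc tangent to $V$ we have $u_\theta^H=0$, and the analogue of \eqref{boundary} now gives $u_r^H=0$. Thus $a_H$ and $b_H$ vanish on a boundary arc, and by Step 2 they vanish identically. So $u$ is tangent to $V$, which proves the first assertion. If $\gamma$ also contains an arc tangent to $H$, the same argument shows that $u$ is tangent to $H$. Then $u$ is constant, which is impossible.
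\end{proof}

\begin{proof}[Proof of Theorem~\ref{cover}]
(1) By Lemma~\ref{discs}, applied to both foliations, the lifted leaves are simply connected. This is equivalent to $\pi_1$-injectivity. They are not spheres, since a compact leaf is homologically nontrivial, so they are planes.

Suppose that two lifted leaves of different foliations meet twice. Join two intersection points by an embedded arc in each leaf. By transversality the arcs meet in finitely many points, so suitable subarcs form a Jordan curve excluded by Lemma~\ref{discs}. Hence such leaves meet at most once. It follows that a lifted leaf meets each product chart of the two foliations in at most one plaque, so it is properly embedded.

(2) Use coordinates $(x,y,z,t)$ on $(\R/2\pi\Z)^4$. Put $\varphi=\frac12(1+\cos(y-z))$ and $\psi=1-\varphi$, and define
$$\omega=dx\wedge dy+d(\varphi\sin x)\wedge dz,\qquad
\eta=dz\wedge dt+d(\psi\sin t)\wedge dy .$$
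Both forms are closed. Each involves only three coordinates, so $\omega^2=\eta^2=0$. Moreover
$$\omega\wedge\eta=(1+\varphi\psi\cos x\cos t)\,dx\wedge dy\wedge dz\wedge dt,$$
which is a volume form because $0\le\varphi\psi\le\frac14$. Along the torus $\{x=\pi,\ y=z\}$ we have $\omega=dx\wedge(dy-dz)$, so this torus is a leaf of $\F_\omega$. Along $\{t=0,\ y=z+\pi\}$ we have $\eta=(dz-dy)\wedge dt$, so this torus is a leaf of $\F_\eta$. The two leaves are disjoint, and so are their lifts. In a product, any two leaves of different foliations meet.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{applications}]
(1) As in \cite{K}, take nonzero self-dual and anti-self-dual harmonic forms $\alpha_+$ and $\alpha_-$. Their squares are harmonic, so their lengths are constant, and we may scale them to be equal. Then $(\alpha_++\alpha_-,\alpha_+-\alpha_-)$ is a symplectic pair, and Theorem~\ref{pairs} applies.

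(2) By \cite{BaG}, the Gromov seminorm of a rational class $c\in H_2(M;\R)$ is the infimum of $2|\chi(\Sigma)|/n$ over singular surfaces $\Sigma$ which represent $nc$, possibly disconnected and without sphere components. Theorem~\ref{weak}(2), applied to both foliations, gives $|e_V(c)|,|e_H(c)|\le\frac12\|c\|$. By the Hahn--Banach theorem, $e_V$ and $e_H$ have singular cocycle representatives of supremum norm at most $\frac12$. Their cup product represents $e(TM)$ and has norm at most $\frac14$.

(3) Near a split torus, let $N$ be the annulus between two small concentric squares in the $p$-plane. Choose closed one-forms $\beta_1=\rho_1(p_1)dp_1$ and $\beta_2=\rho_2(p_2)dp_2$, supported in the top and right sides of $N$ respectively, each with period one. For $(\lambda_1,\lambda_2)\in\Lambda$, integrating $(\lambda_1\beta_1,\lambda_2\beta_2)$ gives a map $h\colon N\to\R^2/\Lambda$.

Regluing by $(q,p)\mapsto(q+h(p),p)$ adds the class $(\lambda_1,\lambda_2)$ to the meridian, so every Luttinger surgery on the torus arises smoothly in this way; see \cite{ADK}. The gluing map preserves both $dq_i\wedge dp_i$, so the new manifold has a symplectic pair. Luttinger surgery preserves the symplectic Kodaira dimension \cite{HL}, which is $-\infty$ exactly for the smooth manifolds underlying rational or ruled ones. The new manifold is therefore not a sphere bundle, and it is aspherical by Theorem~\ref{pairs}.
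\end{proof}

\end{document}
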